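\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}\newcommand{\PP}{\mathbb{P}}\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}\newcommand{\ba}{\mathbf{a}}\newcommand{\bn}{\mathbf{n}}
\newcommand{\hgt}{\operatorname{ht}}\newcommand{\pq}{\preccurlyeq}

\begin{document}
\title{Subconvexity for $L$-functions of cusp forms of large level on ${\rm GL}(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ and $\sigma$ be cusp forms on ${\rm GL}(3)$ over $\Q$ with coprime conductors $q>r$ and otherwise arbitrary ramification. For $r^{1+\eta}\le q\le r^{3+\delta_0}$ we prove $L(1/2,\pi\times\sigma)\ll (qr)^{3/4-\delta}$. We also obtain subconvexity for Dirichlet twists $L(1/2,\pi\otimes\chi)$, in a range where the level of $\pi$ may make up more than three quarters of the conductor on a logarithmic scale.
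\end{abstract}
\maketitle

\section{Introduction}

Much is now known about subconvexity on ${\rm GL}(3)$ at the infinite place. Blomer and Buttcane treated spherical forms \cite{BB1} and the generalized principal series \cite{BB2} with parameters in generic position, and Nelson \cite{Ne} treated all ranks when the parameters grow uniformly. Far less is known at the finite places. Munshi \cite{Mu} considered twists of a fixed form, while Hu and Nelson \cite{HN} and Mitra \cite{Mi} prescribe the ramified local components. None of these results allows a newform of large prime conductor. Such forms do occur in the work of Kumar, Munshi and Singh \cite{KMS}, where they are paired with a ${\rm GL}(2)$ form of a second large prime level.

In this paper we make no assumption on the local components. Let $\pi$ and $\sigma$ be unitary cuspidal automorphic representations of ${\rm GL}_3(\A_\Q)$ with coprime conductors $q$ and $r$. The $L$-function $L(s,\pi\times\sigma)$ has degree nine and conductor $(qr)^3$, so the convexity bound on the critical line is $(qr)^{3/4+\eps}$.

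\begin{theorem}\label{thm1}
There is an absolute constant $\delta_0>0$, and for every $\eta>0$ there is $\delta>0$, with the following property. If
\[ r^{1/3-\delta_0}\le q\le r^{3+\delta_0},\qquad \max(q/r,\,r/q)\ge (qr)^{\eta}, \]
then
\[ L(1/2+it,\pi\times\sigma)\ll (qr)^{3/4-\delta}. \]
\end{theorem}

\begin{theorem}\label{thm2}
Let $\chi$ be a primitive Dirichlet character whose conductor $M$ is coprime to $q$. If
\[ M^{1-\delta_0}\le q\le M^{9+\delta_0},\qquad \max(q/M^3,\,M^3/q)\ge (qM^3)^{\eta}, \]
then
\[ L(1/2+it,\pi\otimes\chi)\ll (qM^3)^{1/4-\delta/3}. \]
\end{theorem}

The implied constants depend on $\eta$ and on an upper bound for $|t|$ and the archimedean parameters. The conductors may be prime, the central characters are arbitrary, and the infinite components may belong to the generalized principal series. Both theorems are unconditional. To our knowledge, no subconvex bound in the level aspect has been published for ${\rm GL}(3)\times{\rm GL}(3)$.

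The exponent $3$ in Theorem \ref{thm1} is a natural barrier. There are about $q^2$ forms of level $q$ with a given central character. A best possible bound for the second moment over this family would therefore give $L(1/2,\pi\times\sigma)\ll q^{1+\eps}$, which is no better than convexity once $q\ge r^3$. Both theorems go past this barrier, at both ends of their range. They do not reach the pure level aspect, where $r$ or $M$ is bounded, and that problem remains open. Our method also misses the diagonal $q=r^{1+o(1)}$.

The idea of the proof is as follows. Above each lattice, a newform of conductor $q$ defines a function on the projective plane modulo $q$. The Rankin--Selberg integral correlates two such functions, one modulo $q$ and one modulo $r$, along the lattice vectors of length about $\sqrt{qr}$. We view these vectors as the edges of a bipartite graph and bound the correlation by counting $4$-cycles with signs. Four vectors spanning $\Q^3$ satisfy exactly one linear relation. On average over the lattice, the count becomes a character sum in the four coefficients of this relation, to which Burgess' bound applies. An amplifier then takes us past $q=r^3$.

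The amplification method is that of Duke, Friedlander and Iwaniec \cite{DFI}, applied to a period as by Michel and Venkatesh \cite{MV}. Jana \cite{Ja} used the same period for a second moment on ${\rm GL}(n)\times{\rm GL}(n)$. The benefit of a second large level was exploited on ${\rm GL}(2)$ by Holowinsky and Munshi \cite{HM}. Sorting tuples of lattice vectors by their linear relations goes back to Rogers \cite{Ro}.

We use the following \emph{notation}. The letters $\eps$ and $A$ denote an arbitrarily small number and a large absolute constant, neither necessarily the same from line to line. Vectors are rows, $e_3=(0,0,1)$, and $v,w,v_i$ always run over primitive vectors of $\Z^3$. We write $v\sim w\ (m)$ if $v\equiv tw \pmod m$ for a unit $t$, and we denote this unit by $v/w$. The set $\PP(m)$ of equivalence classes has $m^{2+o(1)}$ elements, and we fix a representative of each class. The space $\X={\rm SL}_3(\Z)\backslash{\rm SL}_3(\R)$ carries its probability measure. For a lattice in $\R^3$, rescaled to covolume one, $\hgt$ is the reciprocal of the least covolume of a sublattice of rank two. We put $\hgt(g)=\hgt(\Z^3g)$.

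\section{The Rankin--Selberg integral}

\subsection{Newforms}
Let $G={\rm GL}(3)$. Let $Z$ be its centre, $N$ the upper unipotent subgroup and $P$ the stabilizer of $e_3$. Let $K_1(m)\subseteq G(\widehat\Z)$ be the stabilizer of $e_3$ modulo $m$.

We prove both theorems at once. Besides cuspidal representations we admit $\chi\boxplus\chi\boxplus\chi$ for $M>1$. This is the twist by $\chi$ of the generic irreducible representation generated by the completed minimal parabolic Eisenstein series at its centre of symmetry. Its conductor is $M^3$, and its convolution with $\pi$ is $L(s,\pi\otimes\chi)^3$.

From now on each of $\pi,\sigma$ is of one of these two kinds, and at least one is cuspidal. Put $Q=qr$. By symmetry we may assume
\begin{equation}\label{range}
rQ^{\eta}\le q\le r^{3+10\delta_0}\le r^4,\qquad \eta\le 1/2,
\end{equation}
and we may suppose that $Q$ is large. After a shift in $t$, the central characters are trivial on $\R_{>0}$. We denote their product by $\omega$.

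Let $\phi\in\pi$ have Whittaker function $W_\infty\prod_pW_p$, where $W_p$ is the newvector with $W_p(1)=1$ and $W_\infty$ is chosen below. Then $\phi$ is fixed by $K_1(q)$. By \cite{Ma},
\[ W_p({\rm diag}(p^{a+b},p^b,1))=p^{-a-b}A_\pi(p^a,p^b), \]
where $A_\pi(p^a,p^b)$ is the Schur polynomial $s_{(a+b,b,0)}$ in the three parameters of $L(s,\pi_p)$. These parameters are bounded by $p^{5/14}$ \cite{BBr}, and at least one of them vanishes if $p\mid q$. We have
\begin{equation}\label{RS}
\sum_{m,n}|A_\pi(m,n)|^2(mn^2)^{-1-\eps}\ll Q^\eps,
\end{equation}
by \cite[Theorem 2]{Li} in the cuspidal case and by the divisor bound otherwise. We define $\phi'\in\sigma$ and $W'$ in the same way, using the conjugate additive character.

Put $\mathcal S=Z(\A)P(\A)G(\R)K_1(Q)$. This set is stable under right translation by $G(\Q_\ell)$ for $\ell\nmid Q$. On $\mathcal S$ our Eisenstein series behave like cusp forms.

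\begin{lemma}\label{lem1}
For $g\in\mathcal S$ we have $\phi(g)=\sum_{\gamma\in N(\Q)\backslash P(\Q)}W(\gamma g)$, and likewise for $\phi'$.
\end{lemma}

\begin{proof}
Only the Eisenstein case needs an argument. Let $p\mid M$. The degenerate terms of the Fourier expansion factor through the Jacquet modules of $\pi_p$ of types $(2,1)$ and $(1,2)$, and we evaluate them on $P(\Q_p)$-translates of the newvector.

The first module has ramified cuspidal support, so it has no non-zero ${\rm GL}_2(\Z_p)$-fixed vector. Hence the newvector and all its $P(\Q_p)$-translates have image zero there. For the second kind of term, the Iwasawa decomposition reduces us to diagonal translates. These are fixed by ${\rm diag}(\Z_p^\times,1,1)$, which acts on the second module through the non-trivial character $\chi_p$. So their images vanish too.
\end{proof}

Let $\varphi$ be a vector in $\pi$ or $\sigma$ that is fixed by $K_1(m)$. For $g\in{\rm SL}_3(\R)$ put $\varphi_g(v)=\varphi(\gamma_vg)$, where $\gamma_v\in{\rm SL}_3(\Z)$ has last row $v$ and is embedded at the real place. Moving $\gamma_v$ to the finite places, we see that
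\begin{equation}\label{hom}
\varphi_g(v)=\psi(v/w)\varphi_g(w)\qquad\text{if } v\sim w\ (m),
\end{equation}
for a Dirichlet character $\psi$ modulo $m$ determined by the central character. We call it $\psi_1$ for $\pi$ and $\psi_2$ for $\sigma$.

We normalize the Haar measure so that the integral of a $K_1(Q)$-invariant function $H$ over $Z(\A)P(\Q)\backslash\mathcal S$ is $\int_\X\sum_vH(\gamma_vg)\,dg$. By Parseval's identity, the inner product on this quotient of two functions with an expansion as in Lemma \ref{lem1} equals the inner product of their Whittaker functions on $Z(\A)N(\A)\backslash\mathcal S$.

\subsection{The integral}
Let $\Phi\in C_c^\infty(\R^3\setminus\{0\})$ have the parity of $\omega_\infty$, and let $R>0$. Write $g\in\mathcal S$ as $g_\infty zbk$ with $z\in Z(\A_f)$, $b\in P(\A_f)$ and $k\in K_1(Q)$, and put
\[ \Psi_R(g)=\omega(z)^{-1}\Phi\Big(\frac{e_3g_\infty}{R\,|\det(g_\infty b)|^{1/3}}\Big). \]
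This function is left invariant under $P(\Q)$ and $N(\A)$, and its Mellin transform in $R$ is a product of local functions. The integral of $\phi\phi'\Psi_R$ is
\[ I(R)=\int_\X\sum_v\phi_g(v)\phi'_g(v)\Phi(vg/R)\,dg. \]
Parseval's identity and Cauchy's identity for Schur polynomials give, for $\Re s>1$,
\begin{equation}\label{mellin}
\int_0^\infty \frac{I(R)}{R^{3s}}\frac{dR}R=\mathcal Z(s)\sum_{m,n}\frac{A_\pi(m,n)A_\sigma(m,n)}{(mn^2)^s}=\mathcal Z(s)\frac{L(s,\pi\times\sigma)}{L^{(Q)}(3s,\omega)}.
\end{equation}
Here $L^{(Q)}$ omits the primes dividing $Q$, and $\mathcal Z(s)$ is a constant multiple of the archimedean Rankin--Selberg integral of $W_\infty,W'_\infty,\Phi$. It is an entire multiple of $L_\infty(s,\pi\times\sigma)$ and decays rapidly at infinity in vertical strips \cite{J}.

Let $s_0=1/2+it$. By \cite{CPS}, the quotient $\mathcal Z/L_\infty$ is non-zero at $s_0$ for some $W_\infty$, $W_\infty'$ and some Schwartz function of the shape $\mathcal Y(x/|x|)|x|^ae^{-\pi|x|^2}$, where $\mathcal Y$ is a spherical harmonic. We replace the radial factor by a function $u\in C_c^\infty(\R_{>0})$ whose Mellin transform satisfies $\tilde u(3s_0)\ne0$ and $\tilde u(3)=0$. This gives our choice of $\Phi$, for which
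\begin{equation}\label{choice}
(\mathcal Z/L_\infty)(s_0)\neq0,\qquad\int_{\R^3}\Phi=0.
\end{equation}
The Whittaker functions and $\mathcal Z/L_\infty$ vary holomorphically with the inducing parameters \cite{CPS}. By compactness, all archimedean quantities below can therefore be taken uniform when $t$ and these parameters are bounded.

\section{$L$-functions and the amplifier}

The completed $L$-function of $\pi\times\sigma$ is entire, since one factor is cuspidal and $q\ne r$. We invert \eqref{mellin} and shift the contour to $\Re s=2/5$ or $\Re s=3/5$. The convexity bound, which follows from \eqref{RS}, gives
\[ R^{-3/2}I(R)\ll Q^{3/4+\eps}\min(R^2/Q,\,Q/R^2)^{3/20}. \]
Hence \eqref{mellin} remains valid at $s_0$. By \eqref{choice} we obtain, for any $\delta_1>0$,
\begin{equation}\label{basic}
L(s_0,\pi\times\sigma)\ll Q^{3/4+\eps}\Big(Q^{-3\delta_1/20}+Q^{\delta_1}\max_{Q^{-\delta_1}\le R^2/Q\le Q^{\delta_1}}\frac{|I(R)|}{R^3}\Big).
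\end{equation}
We fix $R$ in this range. Let $L\ge Q^{\delta_1}$ be a small power of $Q$.

For a prime $\ell\nmid Q$, let $T_{\ell^j}$ be $\ell^{-j}$ times the sum of the right translations by the cosets $aG(\Z_\ell)$ of integral matrices whose determinant has valuation $j$. Its eigenvalue on $\phi$ is $\lambda_j=A_\pi(\ell^j,1)$. Since $|\lambda_3-2\lambda_1\lambda_2+\lambda_1^3|=1$, we can pick $j=j(\ell)\le3$ with $|\lambda_j|\ge1/3$. Put
\[ F=\sum_{\substack{L\le\ell\le2L,\ \ell\nmid Q\\ \ell\text{ prime}}}\frac{\lambda_j}{|\lambda_j|}\,T_{\ell^j}(\phi'\Psi_R),\qquad F_g(v)=F(\gamma_vg). \]
Transferring the Hecke operators to $\phi$, we find
\begin{equation}\label{amp}
\frac L{\log L}|I(R)|\ll\Big|\int_\X\sum_v\phi_g(v)F_g(v)\,dg\Big|.
\end{equation}

\begin{lemma}\label{lem2}
{\rm (a)} $F_g(v)$ is a sum of $O(L)$ terms $\varphi_g(v)\Phi(vg/R')$ with $L^{-1}\ll R'/R\ll L^2$. Each $\varphi\in\sigma$ is fixed by $K_1(r\ell^3)$ for one of the primes $\ell$. It is a combination, with bounded coefficients, of $O(L^A)$ translates of $\phi'$ by the above matrices $a\in G(\Q_\ell)$.

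{\rm (b)} We have $\int_\X\sum_v|F_g(v)|^2dg\ll R^3L^{12/7}Q^\eps$.
\end{lemma}

\begin{proof}
(a) Sort the cosets according to $\|e_3a\|_\ell=\ell^{-i}$, where $0\le i\le j$. Left multiplication by $K_1(\ell^3)$ preserves $i$. For $g\in{\rm SL}_3(\R)$ we have $\Psi_R(ga)=\omega_\ell(\ell)^{-i}\Phi(e_3g/(R\ell^{i-j/3}))$.

(b) We open the square, pass to Whittaker functions, and write both copies of $\Psi_R$ as Mellin integrals on $\Re s=1/2+\eps$. The integrand becomes an Euler product. The factors away from the amplifying primes contribute $O(Q^\eps)$, by \eqref{RS} for $\sigma$.

At $\ell$, consider the square-integrable spherical Whittaker functions with the relevant central character. They have an orthonormal basis $(\mathbf e_\mu)$, indexed by $\mu=(a+b,b,0)$, in which each $\mathbf e_\mu$ is supported on a single torus coset. Our local vector is
\[ \sum_{a,b\ge0}A_\sigma(\ell^a,\ell^b)\ell^{-s(a+2b)}\mathbf e_\mu=\mathbf e_0+O(\ell^{-1/7}). \]
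By the Casselman--Shalika formula \cite{CS}, $T_{\ell^j}$ acts on this basis by Pieri's rule. In particular it has norm $O(1)$, and $T_{\ell^j}\mathbf e_0$ is orthogonal to $\mathbf e_0$. So a pair $\ell\ne\ell'$ contributes $O(R^3Q^\eps(\ell\ell')^{-1/7})$, and a pair $\ell=\ell'$ contributes $O(R^3Q^\eps)$.
\end{proof}

\section{Mean square estimates}

In this section we are in one of two situations. Either $\varphi=\phi$, $m=q$ and $B=1$. Or $\varphi$ is a vector from Lemma \ref{lem2}(a), $m\le Q$ is a multiple of $r\ell^3$, and $B=L^A$. We let $X\ge1$ and $1\le Y\le Q$.

\begin{lemma}\label{lem3}
We have
\begin{align}
\int_\X\sum_{|vg|\le X}|\varphi_g(v)|^2dg&\ll BX^3(XQ)^\eps,\label{ms1}\\
\int_{\hgt(g)\le Y}\sum_{y\in\PP(m)}|\varphi_g(y)|^2dg&\ll Bm^2Q^\eps,\label{ms2}\\
\sup_{\hgt(g)\le Y}\sum_{y\in\PP(m)}|\varphi_g(y)|^2&\ll BY^Am^2Q^\eps.\label{ms3}
\end{align}
\end{lemma}

\begin{proof}
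Put $f(g)=|\det g|\,\|e_3g\|^{-3}$ on $G(\A)$. The left side of \eqref{ms1} is at most the integral of $|\varphi|^2(X^3f)^{1+\eps}$ over $Z(\A)P(\Q)\backslash\mathcal S$. For a newform, the claim now follows from Parseval's identity and \eqref{RS}. Translation by $a$ changes $f$ by a factor $O(L^A)$, which gives the general case.

Next take $X=Q^A$. If $\hgt(g)\ll Y$, every class $y$ contains $\gg X^3m^{-2}Q^{-\eps}$ primitive vectors with $|vg|\le X$. Hence \eqref{ms1} implies \eqref{ms2}.

The same argument applies to any fixed derivative of $\varphi$ at the real place. The unit ball around $g$ maps to $\X$ with multiplicity $O(Y^A)$, so Sobolev's inequality gives \eqref{ms3}.
\end{proof}

Let $T\ge1$. We call a rational plane $\Pi$ \emph{dense} for $g$ if $(\Pi\cap\Z^3)g$ has covolume at most $T$. We call a pair $(g,v)$ \emph{exceptional} if $\hgt(g)>Y$ or if $v$ lies in a plane that is dense for $g$.

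\begin{lemma}\label{lem4}
If $\varphi$ is cuspidal and $m\ge(TY)^3$, then the exceptional pairs contribute $O(B(m^2+X^3)Y^{-2}Q^\eps)$ to the left side of \eqref{ms1}.
\end{lemma}

\begin{proof}
For $y\in\PP(m)$ let $\Lambda_y=\Z y+m\Z^3$, a lattice of covolume $m^2$. Put $H=\max(\hgt(g),\hgt(\Lambda_yg))$. If the class $y$ meets a dense plane, then $\hgt(\Lambda_yg)\ge m^{1/3}/T$. Thus $H\ge Y$ on exceptional pairs. By Minkowski's second theorem, $y$ contains $O((1+X^3/m^2)H)$ primitive vectors with $|vg|\le X$. It is therefore enough to show
\begin{equation}\label{height}
\int_\X\sum_{y\in\PP(m)}|\varphi_g(y)|^2H^3\,dg\ll Bm^2Q^\eps.
\end{equation}

Let $E(g,s)$ be the spherical Eisenstein series attached to $f^s$. Then $\hgt(g)^3\ll E({}^tg^{-1},1+\eps)$. So \eqref{height} reduces to the bound $\int|\tilde\varphi|^2E(\cdot,1+\eps)\ll BQ^\eps$, taken with respect to the probability measure on $Z(\A)G(\Q)\backslash G(\A)$. Here $\tilde\varphi(g)=\varphi({}^tg^{-1}d)$, and $d\in G(\A_f)$ is either $1$ or ${\rm diag}(m,m,1)$.

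We unfold this integral. The primes $p\nmid m$ contribute $O(Q^\eps)$ by \eqref{RS}. At each remaining place we obtain a local integral $\mathcal J_p(s)=\int_{ZN\backslash G}|\tilde W_p|^2f^s$. If $p^n\,\|\,m$, then $\tilde W_p$ is fixed by the principal congruence subgroup of level $p^{2n}$, so that $f\le p^{6n}$ on its support. Hence
\[ \prod_{p\mid m\infty}\mathcal J_p(1+\eps)\ll m^{6\eps}\prod_{p\mid m\infty}\mathcal J_p(1). \]
Taking residues at $s=1$ shows that the last product is proportional to $\|\varphi\|^2$. It is therefore at most $B$ times the corresponding product for the newform. For the newform, Bernstein's theorem \cite{Be} identifies each finite factor with $\sum_{a,b}|A(p^a,p^b)|^2p^{-a-2b}$, which is $O(1)$.
\end{proof}

\section{Quadruples of lattice vectors}

This section contains the main estimate of the paper. It involves no automorphic forms.

\subsection{Statement of the result}
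Let $m\le q$ be coprime, and let $\psi_1$ and $\psi_2$ be any Dirichlet characters modulo $q$ and $m$ respectively. Let $\Phi$ be as above, so that $\int\Phi=0$. Suppose that $U$ is large in terms of $\Phi$ and that
\[ U^{-1}\le \frac{R_1^2}{qm},\ \frac{R_2^2}{qm}\le U,\qquad U^2\le T\le m^{1/2}. \]
For $y,y'\in\PP(m)$ define
\[ h_g(y,y')=\sum_{v,w}\psi_1(v/w)\psi_2(v/y)\overline{\psi_2(w/y')}\,\Phi(vg/R_1)\overline{\Phi(wg/R_2)}. \]
The sum is over linearly independent $v,w$ that span a plane which is not dense for $g$ and satisfy $v\sim w\ (q)$, $v\sim y\ (m)$ and $w\sim y'\ (m)$.

\begin{lemma}\label{lem5}
There is an absolute constant $c>0$ such that
\[ \int_\X\sum_{y,y'}|h_g(y,y')|^2dg\ll U^A(qm)^{2+\eps}\Big(\frac mq+\frac1T+\frac1{m^c}\Big). \]
\end{lemma}

For the proof we put $D=\sqrt{qm}$ and write $a\pq b$ for $a\ll U^AD^\eps b$. Opening the square gives a sum over quadruples with
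\begin{equation}\label{cycle}
v_1\sim v_2\ (q),\qquad v_2\sim v_3\ (m),\qquad v_3\sim v_4\ (q),\qquad v_4\sim v_1\ (m).
\end{equation}
Each quadruple is weighted by the sign
\begin{equation}\label{sign}
\psi_1(v_1/v_2)\psi_1(v_3/v_4)\psi_2(v_1/v_4)\psi_2(v_3/v_2)
\end{equation}
and by $\Phi(v_1g/R_1)\overline{\Phi(v_2g/R_2)}\Phi(v_3g/R_2)\overline{\Phi(v_4g/R_1)}$. The matrix $V$ with rows $v_1,\dots,v_4$ has rank two or three.

\subsection{Rank two}
Here we take absolute values. Write $V=V_0E$, where the rows of $E$ form a basis of the integer points in the plane spanned by the $v_i$. Let $p_{ij}$ be the $2\times2$ minors of $V_0$, and let $\|V_0\|=\max|p_{ij}|$. Then $q$ divides $p_{12}$ and $p_{34}$, which are both non-zero, and $m$ divides $p_{23}$ and $p_{14}$. Since the plane is not dense,
\begin{equation}\label{size}
q\le\|V_0\|\ll UD^2/T,\qquad\text{and in particular } \|V_0\|<qm.
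\end{equation}
By the mean value formula for pairs of independent vectors \cite{Ro}, the average over $\X$ of the sum over $E$ is bounded by the corresponding integral over $\R^6$. Each class of $V_0$ modulo ${\rm GL}_2(\Z)$ therefore contributes $\pq D^6\|V_0\|^{-3}$.

We count the classes with $\|V_0\|\le X$. Given minors with greatest common divisor $n$ belong to $\pq n$ classes. By \eqref{size}, two rows that are equivalent modulo both $q$ and $m$ agree up to sign.

Together with \eqref{cycle}, this last fact shows that $p_{13}p_{24}\neq0$. It also shows that if one of $p_{23},p_{14}$ vanishes, then $v_3=\pm v_2$ and $v_4=\pm v_1$. There are $\pq X^2/q$ classes of this kind.

In the remaining case no minor vanishes. The relation $p_{13}p_{24}=p_{12}p_{34}+p_{14}p_{23}$ and the divisor bound show that the number of classes is
\[ \pq\sum_nn\Big(\frac X{[n,q]}\Big)^2\Big(\frac X{[n,m]}\Big)^2=\frac{X^4}{D^4}\sum_n\frac{(n,qm)^2}{n^3}\pq\frac{X^4}{D^4}. \]
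Summing dyadically over the range \eqref{size}, we see that rank two contributes
\begin{equation}\label{rank2}
\pq D^4\Big(\frac mq+\frac1T\Big).
\end{equation}

\subsection{Rank three: unfolding}
Let $\bn\in\Z^4$ be the vector of signed maximal minors of $V$, so that $\sum n_iv_i=0$. Write $\bn=k\ba$ with $k\ge1$ and $\ba$ primitive. The map from $V$ to its column lattice identifies the ${\rm SL}_3(\Z)$-orbits having a given $\bn$ with the sublattices of index $k$ in $\ba^\perp\cap\Z^4$.

Let $\mathcal N^+(k,\ba)$ be the number of these orbits that have primitive rows and satisfy \eqref{cycle}. Let $\mathcal N(k,\ba)$ be the sum of \eqref{sign} over them.

The group ${\rm SL}_3(\R)$ acts simply transitively on the real matrices with given $\bn\ne0$. So the integral of the archimedean weight over $g\in{\rm SL}_3(\R)$ depends only on $\bn$, and we denote it by $\mathcal W(\bn/D^3)$. Apart from the conditions on the planes spanned by $v_1,v_2$ and by $v_3,v_4$, the rank three contribution is
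\begin{equation}\label{unfold}
\sum_{k,\ba}\mathcal N(k,\ba)\,\mathcal W(k\ba/D^3).
\end{equation}

The function $\mathcal W(x)$ is supported in $|x|\pq1$. It satisfies
\begin{equation}\label{W}
\mathcal W(x)\pq|x|^{-2},\qquad \partial^\alpha\mathcal W(x)\pq|x|^{-A}\quad(|\alpha|\le4),\qquad\int_{\R^4}\mathcal W=0.
\end{equation}
For the first two claims, take the three rows that give the largest minor to form a scalar matrix. The integral is then restricted to $\|g\|\pq|x|^{-1/3}$, a set of measure $\pq|x|^{-2}$, and we may differentiate under the integral sign. The first bound also holds with absolute values inside the integral. For the third claim, invariance under ${\rm SL}_4(\R)\times{\rm SL}_3(\R)$ shows that Lebesgue measure on $4\times3$ matrices is a constant multiple of $dg\,d\bn$. Hence $\int\mathcal W$ is a multiple of $|\int\Phi|^4=0$.

\subsection{Rank three: trivial bounds}
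We claim that $\mathcal N^+(k,\ba)$ vanishes unless $k=qmj$ for an integer $j$, and that in this case
\begin{equation}\label{Nplus}
\mathcal N^+(k,\ba)\ll j^{2+\eps}\gamma(\ba),\qquad\gamma(\ba)=(a_1,a_2,q)(a_2,a_3,m)(a_3,a_4,q)(a_4,a_1,m).
\end{equation}

Indeed, by \eqref{cycle} there are $t,t'$ modulo $q$ such that every column $x$ of $V$ satisfies $x_2\equiv tx_1$ and $x_3\equiv t'x_4 \pmod q$. These congruences define a sublattice of $\ba^\perp\cap\Z^4$ of index $qe$, where
\[ q/e=(q,\ a_1+ta_2,\ a_4+t'a_3). \]
A given $e$ arises from at most $e^2(a_1,a_2,q)(a_3,a_4,q)$ pairs $t,t'$. The congruences modulo $m$ give an index $me'$ in the same way. Hence $qmee'$ divides $k$. A lattice of rank three has $O(n^{2+\eps})$ sublattices of index $n$. Taking $n=j/(ee')$ and summing over $ee'\mid j$ proves \eqref{Nplus}.

By \eqref{W} and \eqref{Nplus}, a pair $(j,\ba)$ occurs only if $j|\ba|\pq D$, and it contributes
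\begin{equation}\label{single}
\pq D^2\gamma(\ba)|\ba|^{-2}
\end{equation}
in absolute value.

We first dispose of vectors $\ba$ with a zero coordinate. Since $v_1,v_2$ are independent, and so are $v_3,v_4$, neither $(a_3,a_4)$ nor $(a_1,a_2)$ is zero. If $a_4=a_1=0$ or $a_2=a_3=0$, then $|\ba|\ll1$ and all four vectors are equivalent modulo $q$. This forces $q\mid j$, and these terms contribute $\pq D^3m/q\le D^3$.

Otherwise no two cyclically adjacent coordinates vanish. Fixing the four factors of $\gamma$ and counting their multiples, we find
\[ \sum_{\substack{|\ba|\le X\\ a_1a_2a_3a_4=0}}\gamma(\ba)\pq X^3,\qquad \sum_{\substack{|\ba|\le X\\ a_1a_2a_3a_4\ne0}}\gamma(\ba)^2\pq X^4. \]
The first bound shows that the remaining vectors with a zero coordinate contribute $\pq D^3$.

From now on all $a_i$ are non-zero. By the second bound, \eqref{single} and Cauchy's inequality, for each fixed $j$ any set $\mathcal E$ of vectors $\ba$ contributes
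\begin{equation}\label{sparse}
\pq D^2|\mathcal E|^{1/2}.
\end{equation}
Put $J=m^c$ with $c\le1/8$. By \eqref{sparse}, the terms $j>J$ contribute $\pq D^4/J$. For $j\le J$ we call a set \emph{sparse} if it has $\pq D^4J^{-4}$ elements. Sparse sets also contribute $\pq D^4/J$ in total.

We can now remove the condition on dense planes. Suppose that $v_1,v_2$ span a dense plane with primitive normal vector $u\in\Z^3$. Then $u\cdot v_3$ and $u\cdot v_4$ are multiples of $m$ of size $\pq TD$, not both zero, and
\[ a_3(u\cdot v_3)+a_4(u\cdot v_4)=0. \]
So the fraction $a_3/a_4$ has height $\pq TD/m$. There are $\pq D^4T/m$ such vectors $\ba$, and they form a sparse set. The same holds for the plane spanned by $v_3,v_4$. It remains to estimate \eqref{unfold} for $j\le J$.

\subsection{Rank three: cancellation}
The conditions defining $\mathcal N(k,\ba)$ and the sign \eqref{sign} are local. So $\mathcal N(k,\ba)$ is a product of local factors, and the factor at $p$ is defined for all primitive $\ba\in\Z_p^4$. We extend it by zero to imprimitive $\ba$.

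For $p\nmid k$, the local factor only records that the rows are primitive at $p$. It is $0$ if $p$ divides three of the $a_i$, and $1$ otherwise.

At the primes dividing $k$, consider the map that divides each row $v_i$ by a unit $t_i$. It replaces $a_i$ by $t_ia_i$, preserves \eqref{cycle}, and multiplies \eqref{sign} by $\bar\psi(t_1t_3)\psi(t_2t_4)$. Here $\psi=\psi_1\psi_2$ is viewed as a character modulo $k$.

Write $a_i=d_ib_i$, where $d_i>0$, $d_i\mid k^\infty$ and $(b_i,k)=1$. We conclude that
\[ \mathcal N(k,\ba)=\nu(k,\mathbf d)\,\bar\psi(b_1b_3)\psi(b_2b_4)\prod_{i=1}^4\ \sum_{e_i\mid\gcd(b_l:\ l\ne i)}\mu(e_i), \]
where $\nu(k,\mathbf d)$ does not depend on the $b_i$. The proof of \eqref{Nplus} is local at the primes dividing $k$, so it gives $\nu(k,\mathbf d)\ll j^{2+\eps}\gamma(\mathbf d)$.

The vectors $\ba$ with some $d_i>J^8$ form a sparse set, by Rankin's trick. So do those for which three coordinates have a common divisor exceeding $J^2$. At the cost of an error $\pq D^4/J$, we may therefore restrict to $d_i\le J^8$ and $e_i\le J^2$.

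Let $J_1\ge J$. At the same cost we may replace $\mathcal W$ by a function $\mathcal W_0$ from which the part $|x|\ll1/J_1$ has been smoothly removed. By \eqref{W}, we have $\int\mathcal W_0\pq J_1^{-2}$, and the derivatives of $\mathcal W_0$ up to order four are $\pq J_1^A$.

What is left is a combination of $O(J^A)$ sums, with coefficients $O(J^A)$, of the shape
\begin{equation}\label{char}
\sum_{\mathbf b\in\Z^4}\bar\psi(b_1b_3)\psi(b_2b_4)\,\mathcal W_0\Big(\frac{c_1b_1}D,\dots,\frac{c_4b_4}D\Big),\qquad1\le c_i\le J^A.
\end{equation}
The conductor of $\psi$ is at most $D^2$. For a primitive character of any conductor $f>1$, Burgess \cite{Bu} bounds a sum of length $x$ by $O(x^{1/2}f^{3/16+\eps})$. We remove the coprimality to $k$ by M\"obius inversion. It follows that the sum of $\psi$ over an interval of length $x\pq D$ equals $\kappa x$ with an error $\pq D^{7/8}$, where $0\le\kappa\le1$ and $\kappa=0$ unless $\psi$ is principal. Partial summation in each variable now bounds \eqref{char} by
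\[ \pq D^4\big(J_1^{-2}+J_1^AD^{-1/8}\big). \]
We choose $J_1$ to be a sufficiently large fixed power of $J$, and then choose $c$ sufficiently small. Since $m\le D$, the total contribution of rank three is $\pq D^4m^{-c}$. Together with \eqref{rank2}, this proves Lemma \ref{lem5}.\hfill$\square$

\section{Completion of the proof of Theorems \ref{thm1} and \ref{thm2}}

Put $T=Q^{\eta/20}$, $Y=T^{c_1}$ and $L=Y^{c_2}$, where $c_1,c_2>0$ are small absolute constants. We assume that
\begin{equation}\label{room}
q^2\le R^3L^{1/7},
\end{equation}
which will be verified at the end. It remains to estimate the integral in \eqref{amp}.

\subsection{The exceptional pairs}
We decompose $F$ by Lemma \ref{lem2}(a) and apply Cauchy's inequality to each piece. We use Lemma \ref{lem4} for a cuspidal factor and \eqref{ms1} for the other factor. Lemma \ref{lem4} applies because $r\ge Q^{1/5}\ge(TY)^3$ by \eqref{range}. In view of \eqref{room}, the exceptional pairs contribute
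\begin{equation}\label{exc}
\ll R^3L^AY^{-1}Q^\eps.
\end{equation}

\subsection{The diagonal term}
We sort the remaining vectors by their class in $\PP(q)$. By \eqref{hom}, Cauchy's inequality and \eqref{ms2}, the square of their contribution is
\begin{equation}\label{cs}
\ll q^2Q^\eps\int_{\hgt(g)\le Y}\ \sum_{v\sim w\,(q)}\psi_1(v/w)F_g(v)\overline{F_g(w)}\,dg,
\end{equation}
where neither $v$ nor $w$ lies in a dense plane. By Lemma \ref{lem2}(b) and \eqref{room}, the terms $w=\pm v$ contribute
\begin{equation}\label{diag}
\ll q^2R^3L^{12/7}Q^\eps\le R^6L^{2-1/7}Q^\eps.
\end{equation}

\subsection{The off-diagonal term}
Now let $v\sim w\ (q)$ be independent vectors in the support of $F_g$. Suppose that one of them, say $v$, lies in a dense plane with primitive normal vector $u$. Then $q$ divides $u\cdot w$. On the other hand, \eqref{range} gives
\[ |u\cdot w|\le T|wg|\ll TL^AQ^{1/2}=o(q). \]
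So $w$ lies in the same plane. The restriction in \eqref{cs} therefore says exactly that the plane spanned by $v$ and $w$ is not dense, which is the condition in the definition of $h_g$.

We insert Lemma \ref{lem2}(a) for both copies of $F$. Take two pieces $\varphi,\varphi'$, belonging to the primes $\ell,\ell'$, and put $m=r(\ell\ell')^3$. By \eqref{hom}, their contribution to the sum in \eqref{cs} is
\[ \sum_{y,y'\in\PP(m)}h_g(y,y')\varphi_g(y)\overline{\varphi'_g(y')}. \]
We apply Cauchy's inequality, \eqref{ms3}, and Lemma \ref{lem5} with $U=L^A$. The off-diagonal part of \eqref{cs} is then
\begin{equation}\label{off}
\ll q^2\cdot r^2\cdot qr\,(LY)^AQ^\eps\Big(\frac rq+\frac1T+\frac1{r^c}\Big)^{1/2}\ll R^6(LY)^AT^{-c/2}Q^\eps.
\end{equation}

\subsection{The choice of parameters}
Combining \eqref{amp}, \eqref{exc}, \eqref{diag} and \eqref{off}, we obtain
\[ |I(R)|^2\ll R^6Q^\eps\big(L^{-1/7}+L^AY^{-2}+(LY)^AT^{-c/2}\big). \]
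For sufficiently small $c_1$ and $c_2$ the first term dominates. Hence
\[ I(R)\ll R^3L^{-1/14}Q^\eps,\qquad L=Q^{c_3\eta}, \]
with an absolute constant $c_3>0$. We take $\delta_1=c_3\eta/30$. Then \eqref{basic} gives
\[ L(s_0,\pi\times\sigma)\ll Q^{3/4-\delta},\qquad\delta=\delta_1/10. \]

Finally we check \eqref{room}. We have
\[ q^2R^{-3}\le(q/r^3)^{1/2}Q^{3\delta_1/2}=(q/r^3)^{1/2}L^{1/20}. \]
If $q\le r^3$, this is enough. If $q>r^3$, then \eqref{range} holds with $\eta=1/2$, and we run the argument with that value. In this case $L=Q^{c_3/2}$ and $(q/r^3)^{1/2}\le Q^{5\delta_0}$, so \eqref{room} holds with the absolute constant $\delta_0=c_3/200$.

For cuspidal $\pi$ and $\sigma$ this proves Theorem \ref{thm1}. When one of them is $\chi\boxplus\chi\boxplus\chi$, taking cube roots proves Theorem \ref{thm2}.\hfill$\square$

\end{document}
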